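\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\newtheorem{theor}{Theorem}
\numberwithin{equation}{section}
\newcommand{\vf}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Dy}{\mathsf{D}_y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\gm}{\mathfrak m}
\newcommand{\ga}{\mathfrak a}
\newcommand{\Pf}{{\rm Pf}}
\newcommand{\re}{{\rm Re}\,}

\begin{document}

\title{Abnormal Extremals and Treves' Conjecture on Analytic Hypoellipticity for Rank 2 and Generic Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the analyticity of solutions of sums of squares of real analytic vector fields. In 1978 F. Treves conjectured that analytic hypoellipticity fails whenever the characteristic manifold contains a curve that is skew-orthogonal to it. For linearly independent fields such curves are the abnormal extremals of the distribution spanned by the fields. M. Christ proved the conjecture in 1994 for two independent fields in dimension $3$. We prove it for two fields in every dimension $n\geq 4$, and for generic distributions of every rank. Our approach uses regular abnormal extremals and the monotonicity of their Jacobi curves to build exponentially accurate approximate solutions. We find that for $n\geq 4$ a H\"ormander sum of two squares is not analytic hypoelliptic on any open set, and is not Gevrey $s$ hypoelliptic for any $s<3$. This bound is sharp for all Engel and $(2,3,5)$ distributions. For a generic distribution, a sub-Laplacian is analytic hypoelliptic if and only if there are no abnormal extremals.
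\end{abstract}

\section{Introduction}

Let $M$ be a real analytic manifold of dimension $n$, and let $D\subset TM$ be an analytic distribution of rank $l$, where $2\leq l<n$. A {\it sub-Laplacian} of $D$ is an operator which locally has the form
\begin{equation}
\label{P}
P=\sum_{i=1}^l X_i^2+\sum_{i=1}^l f_iX_i+f_0,
\end{equation}
where $X_1,\ldots,X_l$ is an analytic frame of $D$ and the $f_i$ are real analytic functions. Denote by $G^s$, $s\geq 1$, the Gevrey class, defined by local bounds $|\partial^\alpha u|\leq C^{|\alpha|+1}\alpha!^s$. The operator $P$ is {\it $G^s$ hypoelliptic} on an open set $U$ if, for every open $U'\subset U$ and every $u\in\mathcal D'(U')$, the inclusion $Pu\in G^s(U')$ implies $u\in G^s(U')$. For $s=1$ one says {\it analytic hypoelliptic}. If $D$ is bracket generating, then $P$ is $C^\infty$ hypoelliptic \cite{hor}, but it need not be analytic hypoelliptic \cite{bg}.

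Let $\pi:T^*M\to M$ be the projection and $\sigma$ the symplectic form. The characteristic manifold of $P$ is the annihilator $D^\perp$, from which we always remove the zero section. The {\it Goh form} of $\lambda\in D^\perp$ is the skew-symmetric form
$$G_\lambda(X,Y)=\langle\lambda,[X,Y]\rangle$$
on $D(\pi(\lambda))$. The map $\pi_*$ identifies $\ker\sigma|_{D^\perp}(\lambda)$ with $\ker G_\lambda$. A nonconstant smooth curve in $D^\perp$ tangent to $\ker\sigma|_{D^\perp}$ is called an {\it abnormal extremal} in control theory and a {\it Treves curve} in analysis. The distribution is {\it fat} if all the forms $G_\lambda$ are nondegenerate, that is, if $D^\perp$ is symplectic.

Sub-Laplacians of fat distributions are analytic hypoelliptic, by the theorem of Treves \cite{treves} and Tartakoff \cite{tart} (see also \cite{met2}). In the same paper Treves made a conjecture in the opposite direction. For the operators (\ref{P}) it reads as follows: {\it if $D^\perp$ contains a Treves curve, then $P$ is not analytic hypoelliptic.} The history of this conjecture and of its later stratified version is described in \cite{abm}. There the sufficiency part of the later version is disproved, and the necessity part is recorded as open.

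The closest earlier results are the following. M\'etivier \cite{met1} proved the failure of analytic hypoellipticity for a class of second order operators with non-symplectic characteristic manifold, which generalize the example of \cite{bg}. For two vector fields the Goh form vanishes along a Treves curve, and the mechanism is different. Helffer \cite{helffer} reduced homogeneous examples of this kind to a nonlinear eigenvalue problem, which was solved by Pham The Lai and Robert \cite{pr}. Further homogeneous models were treated in \cite{hh}, \cite{christ1}, \cite{chl}. Christ \cite{christ2} proved the conjecture for arbitrary bracket generating pairs of independent fields in $\mathbb R^3$.

To our knowledge two basic cases were left unresolved. The first is that of two vector fields in dimension $n\geq 4$. The second is that of generic distributions of even rank, whose Treves curves lie in a hypersurface of $D^\perp$ on which the rank of $\sigma|_{D^\perp}$ drops. In both cases the operator has functional moduli, and there is no homogeneity or separation of variables to use.

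We settle both cases. The geometric idea comes from Zelenko's work on invariants of rank 2 distributions \cite{zel}, which builds on the variational approach of Agrachev. One passes to the hypersurface of $D^\perp$ where $\sigma|_{D^\perp}$ degenerates, and studies the distribution along a single characteristic curve of this hypersurface. The linearization along this curve is described by the Jacobi curve, which has rank one and is monotone. In arbitrary rank we use the following condition, which is the {\it minimal order} condition of Chitour, Jean and Tr\'elat \cite{cjt}. For even $l$, let $\Pf(\lambda)$ be the Pfaffian of $G_\lambda$ in a local frame of $D$.

\begin{defin}
\label{regdef}
A covector $\lambda\in D^\perp$ is called regular if either $l$ is odd and $\dim\ker G_\lambda=1$, or $l$ is even, $\dim\ker G_\lambda=2$, and $d\,\Pf$ does not vanish on $\ker\sigma|_{D^\perp}(\lambda)$.
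\end{defin}

For $l=2$ the regular covectors form the set $(D^2)^\perp\backslash(D^3)^\perp$ used in \cite{zel}, where $D^{j+1}=D^j+[D,D^j]$.

Our main result (Theorem \ref{main}) is that a single regular covector rules out $G^s$ hypoellipticity near its base point, for all $s<3$ if $l=2$ and for all $s<2$ if $l\geq3$. It follows that a H\"ormander sum of two squares in dimension $n\geq4$ is nowhere analytic hypoelliptic (Theorem \ref{two}). It also follows that the conjecture holds for generic distributions of any rank, and that for them analytic hypoellipticity is equivalent to fatness (Theorem \ref{generic}).

\begin{remark}
{\rm For $l\geq 3$ Theorem \ref{main} overlaps with \cite{met1}. In particular we claim no novelty for odd $l$, where $\sigma|_{D^\perp}$ has constant rank near a regular covector. That case is included because it takes only a few extra lines. We make no claim about arbitrary sums of squares. Analytic hypoellipticity in the sense of germs is a weaker property, which is compatible with Treves curves \cite{hanges}, and we do not consider it.} $\Box$
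\end{remark}

Section 2 gives a normal form of $P$ along a regular abnormal extremal. The velocity of the Jacobi curve appears there as the coefficient of a confining potential in one transversal variable. In section 3 we construct approximate solutions. They are Gaussian beams in the other transversal variables, and are controlled by a weight depending on the point of the extremal, as in Ovsyannikov's proof of the Cauchy--Kovalevskaya theorem. Section 4 contains the theorems and two examples.

\section{Normal form along a regular abnormal extremal}

{\bf 2.1 Preliminaries.} For a vector field $X$ put $h_X(\lambda)=\langle\lambda,X\rangle$. Let $\vec h_X$ be the Hamiltonian lift of $X$, so that $\vec h_Xh_Y=h_{[X,Y]}$. At $\lambda\in D^\perp$ the vectors $\vec h_X(\lambda)$, with $X$ a section of $D$, depend only on $X(\pi(\lambda))$. They form the skew-orthogonal complement of $T_\lambda D^\perp$. Hence
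$$\ker\sigma|_{D^\perp}(\lambda)=\{\vec h_X(\lambda):X(\pi(\lambda))\in\ker G_\lambda\}.$$

Fix a regular covector $\lambda_0$, and put $q_0=\pi(\lambda_0)$. For odd $l$ these kernels form an analytic line field near $\lambda_0$. For even $l$ they are planes transversal to the hypersurface $\{\Pf=0\}$, and they cut out an analytic line field on it. In both cases we get an analytic abnormal extremal $\gamma$ through $\lambda_0$. It consists of regular covectors, and its projection $\xi=\pi(\gamma)$ is immersed.

We give $D$ the metric in which the frame in (\ref{P}) is orthonormal. Passing to another analytic orthonormal frame preserves the form (\ref{P}). We write $l=2p+2$ or $l=2p+1$. {\it For odd $l$, the field $Y$, the variable $x$, and all terms containing them are to be omitted below.}

\medskip
{\bf 2.2 Adapted coordinates.} Given coordinates $(y,x,v_1,\ldots,v_\nu)$ centered at $q_0$, consider the following ideals in the ring of complex valued analytic germs:
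$$\gm=(x,v_1,\ldots,v_\nu),\qquad \ga=(x^3)+(v_1,\ldots,v_\nu)\,\gm .$$

\begin{prop}
\label{nf}
After replacing $\lambda_0$ by $-\lambda_0$ if necessary, one can find an analytic orthonormal frame $X_0,Y,Z_1,\ldots,Z_{2p}$ of $D$, analytic coordinates as above, positive analytic functions $Q(y),b_1(y),\ldots,b_p(y)$, and a function
$$\vf=z-x^2\sum_{k=1}^{2p}c_k(y)v_k+ix^4,\qquad z=v_\nu,\quad \nu>2p,$$
with real analytic $c_k$, such that the following holds. Modulo vector fields with coefficients in $\gm$,
\begin{equation}
\label{nf1}
X_0\equiv\partial_y,\quad Y\equiv\partial_x,\quad Z_{2j-1}\equiv\sqrt{b_j}\,\partial_{v_{2j-1}},\quad Z_{2j}\equiv\sqrt{b_j}\,\partial_{v_{2j}}.
\end{equation}
Modulo $\ga$,
\begin{equation}
\label{nf2}
\begin{array}{ll}
X_0\vf\equiv-Q(y)x^2,& Y\vf\equiv0,\\[1mm]
Z_{2j-1}\vf\equiv-\frac12\sqrt{b_j}\,v_{2j},\quad& Z_{2j}\vf\equiv\frac12\sqrt{b_j}\,v_{2j-1}.
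\end{array}
\end{equation}
Finally, $[Z_{2j-1},Z_{2j}]\vf\equiv b_j(y)$ modulo $\gm$.
\end{prop}

{\bf Proof.} Parametrize $\xi$ by arc length $y$. Choose the frame along $\xi$ so that $X_0=\dot\xi$, the vectors $X_0,Y$ span $\ker G_{\gamma(y)}$, and the only nonzero entries of $G_{\gamma(y)}$ above the diagonal are $G_{\gamma(y)}(Z_{2j-1},Z_{2j})=b_j(y)>0$. This choice can be made analytic, by Rellich's theorem on the diagonalization of analytic one-parameter families of Hermitian matrices, applied to $iG_{\gamma(y)}$. Extend the frame and the functions $b_j$ analytically to a neighborhood of $q_0$. Put $E_0=Y$, and $E_k=b_j^{-1/2}Z_k$ for $k=2j-1,2j$.

Take an analytic submanifold through $q_0$ complementary to $D(q_0)$, with coordinates $w$. Introduce coordinates on $M$ by
$$(y,t,w)\mapsto\exp\Bigl(\sum_k t_kE_k\Bigr)\circ\exp(yX_0)(w),$$
and set $x=t_0$, $v=(t_1,\ldots,t_{2p},w)$. On $\{t=0\}$ we have $X_0=\partial_y$ and $E_k=\partial_{t_k}$, which gives (\ref{nf1}). We also have the identity
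\begin{equation}
\label{radial}
\sum_k t_kE_k=\sum_k t_k\partial_{t_k}.
\end{equation}

The covector $\gamma(y)$ is a combination of the $dw_i$. It is transported by the flow of $X_0$, which acts on $\{t=0\}$ by shifts of $y$, so its coefficients are constant. After a linear change of $w$ we may assume that $\gamma(y)=dz$. The Hamiltonian equation for $\gamma$ now says that $d(X_0z)=0$ along $\xi$. Thus $X_0z\in\gm^2$, and $X_0z\equiv-Q(y)x^2$ modulo $\ga$ for some function $Q$.

The functions $E_kz$ vanish for $t=0$, so $E_kz\equiv\sum_i m_{ik}(y)t_i$ modulo $\gm^2$. By (\ref{radial}) the matrix $(m_{ik})$ is skew-symmetric, and therefore $2m_{ik}=G_{\gamma(y)}(E_i,E_k)$. In particular $Yz\in\gm^2$. By (\ref{radial}) again, $Yz$ vanishes for $v=0$, so $Yz\in\ga$. For $k\geq1$ let $c_k(y)$ be the coefficient of $x^2$ in $E_kz$. Replacing $z$ by $\vf$ cancels these terms and changes nothing else modulo $\ga$. This proves (\ref{nf2}). The last assertion holds because $d\vf=dz$ along $\xi$.

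It remains to show that $Q\neq0$. Since $d(Yz)=0$ on $\xi$, the vector $\vec h_Y(\gamma(y))$ is the velocity at $x=0$ of the curve $x\mapsto dz|_{(y,x,0)}$. Extend the matrix of $G$ and its Pfaffian to $T^*M$ by the same formulas. On this curve the rows corresponding to $X_0$ and $Y$ are $O(x)$, and $[X_0,Y]z=2Q(y)x+O(x^2)$. Consequently
$$\vec h_Y\Pf=2Q\,b_1\cdots b_p\quad\mbox{along }\gamma.$$
Also $\vec h_{X_0}\Pf=0$ along $\gamma$, so regularity means that $Q\neq0$. Replacing $\gamma$ by $-\gamma$ reverses the sign of $Q$. $\Box$

\begin{remark}
{\rm Up to sign, $2Q$ equals $\sigma([\vec h_{X_0},\vec h_Y],\vec h_Y)$. For $l=2$ this is the velocity of the Jacobi curve of $\gamma$, evaluated on $\vec h_Y$. So the inequality $Q>0$ is the rank one and monotonicity property of \cite[Proposition 2.2]{zel}. The higher invariants of the Jacobi curve will enter only the terms treated as a perturbation.} $\Box$
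\end{remark}

{\bf 2.3 The conjugated operator.} Let $\tau$ be a large parameter. We distinguish three cases, and define two scales $g\leq R$ in each of them:
$$\begin{array}{lll}
\mbox{case I:}&l=2,&g=R=\tau^{1/3};\\
\mbox{case II:}&l\geq4\mbox{ even},\quad&g=\tau^{1/4},\ R=\tau^{1/2};\\
\mbox{case III:}\quad&l\mbox{ odd},&g=R=\tau^{1/2}.
\end{array}$$
Note that $g^2R=\tau$ when $x$ is present, and that $R=\sqrt\tau$ when $p\geq1$. Put
$$\beta(y)=\sum_jb_j(y),\qquad\mu(y)=\sqrt{\tau\beta(y)},\qquad\Phi=i\tau\vf-\int_0^y\mu(y')\,dy'.$$
In case I we have $\mu=0$. On $L^2(\mathbb R^\nu)$ consider the operators
$$a_k=\tau^{-1/2}\Bigl(\partial_{v_k}+\frac{\tau v_k}2\Bigr),\qquad B_j=\sqrt\tau\,(a_{2j-1}-ia_{2j}),$$
$$\cN=\sum_ka_k^*a_k,\qquad\Lambda=\sum_jb_j(0)B_j^*B_j.$$
The $a_k$ are annihilation operators, and
\begin{equation}
\label{ladder}
v_k=\tau^{-1/2}(a_k+a_k^*),\qquad\partial_{v_k}=\tfrac12\tau^{1/2}(a_k-a_k^*).
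\end{equation}
After a unitary linear change of the $a_k$, the operators $B_j/\sqrt{2\tau}$ are among them. The corresponding Hermite basis diagonalizes $\cN$ and all $B_j^*B_j$, and the eigenvalues of $B_j^*B_j$ are integer multiples of $2\tau$. The kernel of $\cN$ is spanned by the normalized Gaussian $\Omega={\rm const}\cdot e^{-\tau|v|^2/4}$.

Write $\widehat X=e^{-\Phi}Xe^\Phi$ for any operator $X$, and put $F_j=Z_{2j-1}-iZ_{2j}$. Proposition \ref{nf} gives
\begin{equation}
\label{hats}
\begin{array}{ll}
\widehat X_0=\partial_y-i\tau Q(y)x^2-\mu(y)+\ldots,\quad&\widehat Y=\partial_x+\ldots,\\[1mm]
\widehat F_j=\sqrt{b_j(y)}\,B_j+\ldots,&\widehat{\overline F}_j=-\sqrt{b_j(y)}\,B_j^*+\ldots
\end{array}
\end{equation}
Here the dots stand for finite sums of {\it remainder terms}
\begin{equation}
\label{rem}
f\tilde v\,\partial_y,\quad f\tilde v\,\partial_x,\quad f\tilde v\,\partial_{v_k},\quad f\sqrt\tau\,\tilde v,\quad f\tau\tilde vv_k,\quad f\tau x^3 .
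\end{equation}
The letter $f$ denotes analytic germs independent of $\tau$, and $\tilde v$ is any of $x,v_1,\ldots,v_\nu$. We call {\it principal terms} the expressions $f\partial_y$, $f\tau x^2$, $f\partial_x$ and, if $p\geq1$, also $f\sqrt\tau$, $fB_j$, $fB_j^*$.

Let $\Dy=-i\partial_y$. When $\Dy$ is substituted for $\eta$ in a polynomial, it is placed to the right of the coefficients. From (\ref{hats}) and the identity $Z_{2j-1}^2+Z_{2j}^2=\overline F_jF_j+i[Z_{2j-1},Z_{2j}]$ we obtain
$$-\widehat P=\cM(y,\Dy)+\mathcal R,$$
where
$$\cM(y,\eta)=-\partial_x^2+\sum_jb_j(y)B_j^*B_j+\bigl(\tau Q(y)x^2-\eta\bigr)\bigl(\tau Q(y)x^2-\eta-2i\mu(y)\bigr).$$
The term $\tau\beta$ coming from the brackets has cancelled with $-\mu^2$. The operator $\mathcal R$ is a finite sum of terms of three types:

\medskip
(R1) products, in either order, of a remainder term with a principal or a remainder term;

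(R2) single principal terms, single remainder terms, and functions $f$;

(R3) only if $p\geq1$, the terms $f\partial_{v_k}$ and $f\tau\tilde v$, which come from the brackets.

\medskip
Using the Leibniz rule, we rewrite $\mathcal R$ once and for all as a sum of {\it ordered terms}
\begin{equation}
\label{ordered}
f\,\tau^\kappa x^m\,\mathsf w\,\partial_x^d\partial_y^{d'},\qquad d+d'\leq2,
\end{equation}
where $\mathsf w$ is a product of at most four of the operators $v_k,\partial_{v_k},B_j,B_j^*$. Put $J=\lfloor R\rfloor$. Let $\mathcal R^J$ be obtained by replacing each $f$ in (\ref{ordered}) with its Taylor polynomial $f^J$ of degree $J$ in $v$. We will work with the operator
\begin{equation}
\label{Ptau}
P_\tau=\cM(0,\Dy)+{\bf 1}_{\{|x|\leq\tau^{-1/10}\}}\Bigl(\cM(y,\Dy)-\cM(0,\Dy)+\mathcal R^J\Bigr).
\end{equation}
It is defined for all real $(x,v)$ and all small complex $y$.

\section{Construction of approximate solutions}

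Let $\cH=L^2(\mathbb R_x\times\mathbb R_v^\nu)$, with norm $\|\cdot\|$. Let $\Pi_N$ be the spectral projection onto $\{\cN\leq N\}$, and put $\cH_N=\Pi_N\cH$. Denote by $\cB_N$ the space of $u\in\cH_N$ such that $\partial_x^2u$, $x^2\partial_xu$ and $x^4u$ belong to $\cH$, with its natural Hilbert norm $\|\cdot\|_\cB$. Throughout, $c$ and $C$ are positive constants independent of $\tau$.

We introduce a second parameter $A\geq1$, to be fixed in subsection 3.4. Until then all constants are independent of $A$, and $\tau$ is taken large in terms of $A$. For $k=1,2$ put $T_k(y)=e^{(k+iAy)\cN}$. Conjugation by $T_k$ turns $\Dy$ into $\Dy-A\cN$. Hence
\begin{equation}
\label{conj}
T_kP_\tau T_k^{-1}=L(\Dy)+K^{(k)}(y,\Dy),
\end{equation}
where $K^{(k)}$ comes from the second summand in (\ref{Ptau}), and
$$L(\eta)=-\partial_x^2+\Lambda+(W-\eta)(W-\eta-2i\mu_0),$$
$$W=V+A\cN,\qquad V=\tau Q(0)x^2,\qquad\mu_0=\mu(0).$$
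The operators $x,\cN,\Lambda$ commute, so we may define
$$H=W+|\eta|+g,\qquad\om=\bigl(\Lambda+H(W+R)\bigr)^{1/2},$$
$$\|u\|_\eta=\|\partial_x^2u\|+\|\om\partial_xu\|+\|\om^2u\|.$$
Note that $\om^2\geq gR$. For $N\leq R$ and $|\eta|\leq CR$, the norms $\|\cdot\|_\eta$ and $\|\cdot\|_\cB$ on $\cB_N$ agree up to factors $\tau^C$.

\medskip
{\bf 3.1 The model pencil.} We use the following theorem of Pham The Lai and Robert \cite{pr}, reproved in \cite[Theorem 3.1]{chl}: {\it there is $\zeta\in\mathbb C$ for which the equation $-u''+(X^2-\zeta)^2u=0$ has a nonzero Schwartz solution on $\mathbb R$.} By scaling, $X^2$ may be replaced by $Q(0)X^2$.

\begin{prop}
\label{model}
There are $\zeta_0\in\mathbb C$, $\rho_0>0$ and unit vectors $\psi_0=\psi_0(\tau)\in\cB_0$ such that
\begin{equation}
\label{quasi}
\|\psi_0\|_{g\zeta_0}\leq CgR,\qquad\|L(g\zeta_0)\psi_0\|=o(gR),
\end{equation}
and such that the operator $L(\eta):\cB_N\to\cH_N$ is invertible, with
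\begin{equation}
\label{max}
\|u\|_\eta\leq C\|L(\eta)u\|,
\end{equation}
in each of the following situations:

{\rm (a)} $\eta$ lies on the circle $\Gamma_1=\{|\eta-g\zeta_0|=g\rho_0\}$, and $AN\leq g\rho_0/2$;

{\rm (b)} case II holds, $N$ is arbitrary, and $\eta$ lies on the circle $\Gamma_2=\{|\eta+\rho_2e^{i\pi/4}|=\rho_2\}$, where $\rho_2=\mu_0/200$.
\end{prop}

{\bf Proof.} Decomposing in the Hermite basis, we may regard $\cN$ and $\Lambda$ as numbers. Then $L(\eta)=-\partial_x^2+S$, where $S=\Lambda+(W-\eta)(W-\eta-2i\mu_0)$.

In case III take $\zeta_0=0$, $\psi_0=\Omega$ and a small $\rho_0$. In situation (a) we have $c\rho_0\tau\leq|S-\Lambda|\leq C\rho_0\tau$, while $\Lambda=0$ or $\Lambda\geq c\tau$. Hence $|S|\geq c\om^2$, as required. From now on we consider cases I and II.

{\it Step 1: a sector containing $S$.} Let $\eta\in\Gamma_2$ in case II, and let $\eta=0$ in case I. We claim that there is $\theta=\theta(\eta)$ such that
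\begin{equation}
\label{sector}
\cos\theta\geq c,\qquad\re(e^{i\theta}S)\geq c\bigl(\Lambda+(W+|\eta|)(W+\mu_0)\bigr)\quad\mbox{for all }W\geq0.
\end{equation}
In case I take $\theta=0$. In case II we have $|\eta|\leq\mu_0/100$ and $\arg(-\eta)\in[-\pi/4,3\pi/4]$, with the convention $\arg0=0$. So $|W-\eta|\geq c(W+|\eta|)$, and $\arg(W-\eta)$ lies between $0$ and $\arg(-\eta)$. The factor $W-\eta-2i\mu_0$ has modulus at least $c(W+\mu_0)$ and argument in $[-\pi/2-0.01,0]$.

If $\arg(-\eta)\leq0$, the argument of the product of the two factors lies in $[-3\pi/4-0.01,0]$. If $\arg(-\eta)>0$, it lies in $[-\pi/2-0.01,\pi/4+0.06]$. Indeed, for $W\geq\mu_0/10$ the first factor has argument at most $0.11$, and for $W\leq\mu_0/10$ the second has argument at most $-\pi/2+0.06$. Each of the two sectors contains the positive axis and has opening less than $\pi$. This gives (\ref{sector}).

{\it Step 2: an a priori estimate.} We show that
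\begin{equation}
\label{apriori}
\|u\|_\eta\leq C\bigl(\|L(\eta)u\|+gR\|u\|\bigr)
\end{equation}
if $\eta/g$ stays in a fixed bounded set, and also if $\eta\in\Gamma_2$ in case II. Considering $W\geq g/\delta$ and $W\leq g/\delta$ separately, we see that
$$g(W+R)\leq\delta\om^2+(1+\delta^{-1})gR\qquad\mbox{for every }\delta>0 .$$
Together with (\ref{sector}) this yields $\re(e^{i\theta}S)\geq c\om^2-CgR$ for the values of $\eta$ in Step 1, which include $\eta=0$. The same inequality follows for bounded $\eta/g$, with $\theta=\theta(0)$, because $S$ and $\om^2$ then differ from their values at $\eta=0$ by $O(g(W+R))$.

Further, $|\partial_xV|\leq C\sqrt{\tau V}\leq C\sqrt{gR}\,(V+g)$, so $|\partial_x\om|\leq C\sqrt{gR}\,\om$. For $u\in C_c^\infty(\mathbb R)$, integration by parts now gives
$$\re\bigl(e^{i\theta}\langle L(\eta)u,\om^2u\rangle\bigr)\geq c\|\om\partial_xu\|^2+c\|\om^2u\|^2-CgR\|\om u\|^2 .$$
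Since $\|\om u\|^2\leq\|u\|\,\|\om^2u\|$, we obtain the bound (\ref{apriori}) for $\|\om^2u\|$ and $\|\om\partial_xu\|$. The bound for $\|\partial_x^2u\|$ follows from $|S|\leq C\om^2$. The estimate extends to $\cB_N$ by density.

{\it Step 3: situation {\rm (b)}.} By (\ref{sector}) and the lower bound for the harmonic oscillator,
$$|\langle L(\eta)u,u\rangle|\geq c\bigl(\|\partial_xu\|^2+\mu_0\langle Vu,u\rangle\bigr)\geq c\sqrt{R\tau}\,\|u\|^2=cgR\|u\|^2.$$
With (\ref{apriori}) this proves (\ref{max}).

{\it Step 4: situation {\rm (a)}.} If $\Lambda\neq0$, then $\om^2\geq c\tau$, which is much larger than $gR$. In this case (\ref{apriori}) already implies (\ref{max}). Let $\Lambda=0$. Put $x=\varepsilon X$ with $\varepsilon=(gR)^{-1/2}$, and put $\zeta=(\eta-A\cN)/g$. Then
$$\frac{L(\eta)}{gR}=-\partial_X^2+\frac gR\bigl(Q(0)X^2-\zeta\bigr)^2-2i\sqrt{\beta(0)}\,\bigl(Q(0)X^2-\zeta\bigr).$$
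Let $L_\infty(\zeta)$ be the limit of this expression as $\tau\to\infty$. Let $\mathcal Z$ be the set of $\zeta$ for which $L_\infty(\zeta)u=0$ has a nonzero solution with $u,u'',X^2u',X^4u\in L^2$.

The set $\mathcal Z$ is closed and discrete, and it contains a point $\zeta_0$ with a Schwartz eigenfunction $\phi_0$. In case I this follows from the theorem quoted above and the analytic Fredholm theorem, since $L_\infty(0)$ is invertible. In case II the operator $L_\infty$ is a complex harmonic oscillator. Its $L^2$ eigenfunctions are Hermite functions of a complex multiple of $X$, and $\mathcal Z$ is an arithmetic progression. Normalize $\phi_0$ in $L^2$ and put
\begin{equation}
\label{psi0}
\psi_0=\varepsilon^{-1/2}\phi_0(x/\varepsilon)\,\Omega(v).
\end{equation}
Then (\ref{quasi}) holds.

Choose $\rho_0$ so that $\zeta_0$ is the only point of $\mathcal Z$ in the disc $|\zeta-\zeta_0|\leq2\rho_0$. In situation (a) we have $\rho_0/2\leq|\zeta-\zeta_0|\leq3\rho_0/2$. Suppose that $\|u\|=1$ and $\|L(\eta)u\|=o(gR)$ along a sequence $\tau\to\infty$. By (\ref{apriori}), the rescaled functions $u$ are bounded in $H^2$, and $X^2u$ is bounded in $L^2$. In case I the same is true of $X^2u'$ and $X^4u$. A subsequence therefore converges in $L^2$ to a nonzero solution of $L_\infty(\zeta)u=0$, and this produces a point of $\mathcal Z$ in the annulus, a contradiction. Thus $\|L(\eta)u\|\geq cgR\|u\|$, and (\ref{max}) follows from (\ref{apriori}).

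Finally, $L(\eta)$ differs from the invertible quartic oscillator $-\partial_x^2+V^2:\cB_N\to\cH_N$ by a compact operator. Hence its injectivity implies its invertibility. $\Box$

\medskip
{\bf 3.2 Estimate of the perturbation.}

\begin{prop}
\label{pert}
Fix $C_1>0$, and let $A$ be sufficiently large. For $k=1,2$, complex $|y|\leq1/A$, $|\eta|\leq C_1R$ and $u\in\cB_R$, one has
$$\|K^{(k)}(y,\eta)u\|\leq CA^{-1/2}\|u\|_\eta .$$
\end{prop}

{\bf Proof.} We assign to each factor a {\it size}, which is a positive function of $x,\cN,\Lambda$:
$$[x]=\min\bigl\{\sqrt{H/\tau},\,\tau^{-1/10}\bigr\},\qquad[v_i]=\sqrt{(\cN+1)/\tau},\qquad[\partial_{v_i}]=\sqrt{\tau(\cN+1)},$$
$$[\partial_x]=\om,\quad[\partial_y]=H,\quad[B_j]=[B_j^*]=\sqrt{\Lambda+\tau},\quad[f]=1,\quad[\tau^\kappa]=\tau^\kappa.$$
The size of a product is the product of the sizes. Passing to ordered terms does not increase the size. Indeed, a commutator with $f$ deletes one of the factors $\partial_y,\partial_x,\partial_{v_i},B_j,B_j^*$, each of size at least $1$. The commutator of $\partial_x$ with $x$ deletes a pair of size $[x]\,\om\geq\sqrt{g/\tau}\sqrt{gR}=1$.

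Consider an ordered term (\ref{ordered}) of size $\mathsf s$. We claim that its contribution to $K^{(k)}(y,\eta)u$ has norm at most
\begin{equation}
\label{size}
C\,\|\mathsf s\,\om^{-d}\partial_x^du\|.
\end{equation}
We check this for each fixed $x$. After conjugation $\partial_y$ becomes $i(\eta-A\cN)$, which has modulus at most $H$. On the support of the indicator in (\ref{Ptau}) we have $|x|\leq C[x]$. Conjugation multiplies creation and annihilation operators by the bounded numbers $e^{\pm(k+iAy)}$. Each of these operators shifts the Hermite basis and changes $\cN+1$ and $\Lambda+\tau$ by bounded factors. Hence, by (\ref{ladder}), the conjugate of $\mathsf w$ sends any vector $\psi$ to a vector of norm at most $C\|[\mathsf w]\psi\|$.

It remains to bound $f^J=\sum_{|\alpha|\leq J}f_\alpha(y,x)v^\alpha$, where $|f_\alpha|\leq C^{|\alpha|+1}$. All vectors that occur satisfy $\cN\leq3R$, and on such vectors the conjugate of $v_i$ has norm at most $C\sqrt{R/\tau}\leq C\tau^{-1/4}$. So the conjugate of $f^J$ is uniformly bounded, and (\ref{size}) is proved.

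By (\ref{size}), it is enough to show that the terms (R1)--(R3) have size at most $C\delta\om^2$ for $\cN\leq R$, where $\delta=A^{-1/2}$. For large $\tau$ we have
$$A(\cN+1)\leq H,\quad[v_i]\leq[x],\quad g\leq H\leq C\om,\quad RH\leq\om^2,$$
and both $\tau^{-1/10}$ and $g^{-1/2}$ are at most $\delta$. For the remainder terms (\ref{rem}) this gives
$$[\tilde v\partial_{v_i}],\ [\tau\tilde vv_i]\leq\sqrt{H(\cN+1)}\leq\delta H,\qquad[\tilde v\partial_y],\ [\tau x^3]\leq\tau^{-1/10}H\leq\delta H,$$
$$[\sqrt\tau\,\tilde v]\leq\sqrt H\leq\delta H,\qquad[\tilde v\partial_x]\leq[x]\,\om.$$
Since $[x]\leq\delta$ and $R[x]\leq\sqrt H\leq C\delta\om$, the size $\mathsf s$ of any remainder term satisfies
$$\mathsf s\leq C\delta\om,\qquad R\,\mathsf s\leq C\delta\om^2.$$
Every principal term has size at most $C(\om+R)$. This settles (R1). It also settles (R2), because $\om+R\leq C\om^2/g$. The terms (R3) occur only when $R=\sqrt\tau$, and have size at most $\sqrt{\tau H}=R\sqrt H\leq\delta\om^2$.

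Finally, $\cM(y,\Dy)-\cM(0,\Dy)$ is a combination, with coefficients $O(|y|)$, of the operators $B_j^*B_j$ and of terms of size at most $C(H^2+RH)\leq C\om^2$. Since $\|B_j^*B_ju\|\leq C\|\Lambda u\|$ and $|y|\leq\delta$, it satisfies the required bound as well. $\Box$

\medskip
{\bf 3.3 A lemma on equations with operator coefficients.} Let $\Gamma$ be the circle $|\eta-\eta_0|=\rho$, and let $r>0$. For a holomorphic germ $f$ at $y=0$ with values in a Hilbert space, put
$$f_j=\bigl(\rho^{-1}(\Dy-\eta_0)\bigr)^jf(0),\qquad|f|_{\Gamma,r}=\Bigl(\sum_{j\leq r\rho}\|f_j\|^2\Bigr)^{1/2}.$$
Thus
\begin{equation}
\label{borel}
f(y)=e^{i\eta_0y}\sum_{j\geq0}f_j\frac{(i\rho y)^j}{j!}.
\end{equation}
In particular $(yf)_j=jf_{j-1}/(i\rho)$, and so
\begin{equation}
\label{ysmall}
|yf|_{\Gamma,r}\leq r|f|_{\Gamma,r}.
\end{equation}

\begin{lemma}
\label{ode}
Let $\mathcal E\subset\mathcal F$ be continuously embedded Hilbert spaces. Let $L(\eta)$ and $K(y,\eta)$ be polynomials in $\eta$ whose coefficients are bounded operators from $\mathcal E$ to $\mathcal F$, those of $K$ being holomorphic for $|y|\leq2r$. Assume that $L(\eta)$ is invertible on $\Gamma$, and that $\|K(y,\eta)L(\eta)^{-1}\|\leq1/4$ for $\eta\in\Gamma$ and $|y|\leq2r$.

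Then for every $\mathcal F$-valued holomorphic germ $f$ there is an entire $\mathcal E$-valued function $u$ such that $\bigl(L(\Dy)+K(y,\Dy)\bigr)u-f$ vanishes at $0$ to order greater than $r\rho$. For both $\mathcal X=\mathcal E$ and $\mathcal X=\mathcal F$ it satisfies
$$\|u(y)\|_{\mathcal X}\leq2|f|_{\Gamma,r}\;e^{(|\eta_0|+\rho)|y|}\sup_{\eta\in\Gamma}\|L(\eta)^{-1}\|_{\mathcal F\to\mathcal X}.$$
\end{lemma}

{\bf Proof.} We use the standard calculus of Toeplitz operators. Identify a square summable sequence $(h_j)_{j\geq0}$ with the entire function given by (\ref{borel}), and also with the Fourier series $\sum h_je^{-ij\theta}$. For a continuous operator function $\mathcal A$ on $\Gamma$, let ${\rm T}_{\mathcal A}$ multiply this series by $\mathcal A(\eta_0+\rho e^{i\theta})$ and discard the positive Fourier modes. Then $\|{\rm T}_{\mathcal A}\|\leq\sup_\Gamma\|\mathcal A\|$. If $\mathcal A$ is a polynomial, then ${\rm T}_{\mathcal A}=\mathcal A(\Dy)$. In this case also ${\rm T}_{\mathcal A}{\rm T}_{\mathcal A'}={\rm T}_{\mathcal A\mathcal A'}$ for every $\mathcal A'$, because multiplication by $\mathcal A$ preserves the span of the positive modes.

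Write $K=\sum_my^mK_m(\eta)$ and look for $u={\rm T}_{L^{-1}}h$. Then
$$(L+K)u=h+\sum_my^m\,{\rm T}_{K_mL^{-1}}h.$$
By Cauchy's inequalities, $\|K_mL^{-1}\|\leq\frac14(2r)^{-m}$ on $\Gamma$. Take $h$ supported on the indices $j\leq r\rho$, and retain only these indices in the last sum. By (\ref{ysmall}), the sum then defines an operator of norm at most $1/2$. So there is $h$ with $\|h\|_{\ell^2}\leq2|f|_{\Gamma,r}$ such that $((L+K)u)_j=f_j$ for all $j\leq r\rho$. The bound for $u$ follows from (\ref{borel}). $\Box$

\medskip
{\bf 3.4 The amplitude.}

\begin{prop}
\label{ampl}
There is $y_0>0$ with the following property. For all large $\tau$ there is a smooth function $\psi:[-y_0,y_0]\to\cB_R$ such that $\|\psi(0)-\psi_0\|\leq1/3$ and
$$\|P_\tau\psi(y)\|\leq e^{-cR},\qquad\|\partial_y^j\psi(y)\|_\cB\leq\tau^Ce^{CR|y|}\quad(j=0,1,2).$$
\end{prop}

{\bf Proof.} We begin with an observation. Let $G$ be $g$ or $R$. Let $F$ be an $\cH$-valued holomorphic function on a fixed disc $|y|\leq r'$, with $\|F(y)\|\leq\tau^Ce^{CG|y|}$. Suppose that for some $N\geq cG$ the function $\Pi_NF$ vanishes at $0$ to order at least $cG$. Then the Schwarz lemma gives
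\begin{equation}
\label{schwarz}
\|e^{-\cN}F(y)\|\leq\tau^C\Bigl(e^{CGr'}(|y|/r')^{cG}+e^{-N+CG|y|}\Bigr)\leq e^{-c'G}
\end{equation}
on a smaller disc, whose radius does not depend on $\tau$.

{\it First step.} Put $\eta_0=g\zeta_0$, $r=1/(2A)$ and $N_1=g\rho_0/(2A)$. For large $A$, Propositions \ref{model} and \ref{pert} allow us to apply Lemma \ref{ode} on $\Gamma_1$, with $\mathcal E=\cB_{N_1}$, $\mathcal F=\cH_{N_1}$ and $K=\Pi_{N_1}K^{(2)}$. We take
$$f=-(L+K)\bigl(e^{i\eta_0y}\psi_0\bigr)=-e^{i\eta_0y}\Bigl(L(\eta_0)\psi_0+\sum_my^mK_m(\eta_0)\psi_0\Bigr).$$
By (\ref{quasi}), (\ref{ysmall}), Proposition \ref{pert} and Cauchy's inequalities,
$$|f|_{\Gamma_1,r}\leq\bigl(o(1)+CA^{-1/2}\bigr)gR.$$
On $\Gamma_1$ the norm of $L^{-1}$ as an operator in $\cH_{N_1}$ is at most $C/(gR)$. We now fix $A$ so large that the solution $u$ given by the lemma satisfies $\|u(0)\|\leq1/4$ for all large $\tau$. From here on the constants may depend on $A$.

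Put $\tilde u=e^{i\eta_0y}\psi_0+u$. This function has $\cB$-norm at most $\tau^Ce^{Cg|y|}$, and by Cauchy's inequalities so do its first two derivatives. Hence $F_1=(L+K^{(2)})\tilde u$ satisfies the assumptions of (\ref{schwarz}) with $G=g$ and $N=N_1$. Put $u_1=e^{-\cN}\tilde u$. By (\ref{conj}) we have $(L+K^{(1)})u_1=e^{-\cN}F_1$. So there is a fixed $r_2\in(0,r/2)$ such that
\begin{equation}
\label{first}
\|(L+K^{(1)})u_1(y)\|\leq e^{-cg}\qquad\mbox{for complex }|y|\leq2r_2.
\end{equation}
Since $e^{-\cN}$ is a contraction which fixes $\psi_0$, we also have $\|u_1(0)-\psi_0\|\leq1/4$.

For real $y$ the operator $T_1(y)^{-1}$ is a contraction and fixes $\psi_0$. Therefore in cases I and III, where $g=R$, the function $\psi=T_1^{-1}u_1$ has all the required properties.

{\it Second step.} In case II the error $e^{-cg}$ must be improved to $e^{-cR}$. We apply Lemma \ref{ode} on $\Gamma_2$, with $r_2$ in place of $r$, and with
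$$\mathcal E=\cB_R,\quad\mathcal F=\cH_R,\quad K=\Pi_RK^{(1)},\quad f=-\Pi_R(L+K^{(1)})u_1.$$
The center of $\Gamma_2$ has modulus $\rho_2$. So for $j\leq r_2\rho_2$, estimate (\ref{first}) and Cauchy's inequalities give
$$\|f_j\|\leq\sum_{m\leq j}\binom jm\frac{m!\,e^{-cg}}{(2r_2\rho_2)^m}\leq e^{-cg}\sum_{m\geq0}\Bigl(\frac j{2r_2\rho_2}\Bigr)^m\leq2e^{-cg}.$$
The lemma provides a correction of $\cB$-norm at most $\tau^Ce^{-cg+CR|y|}$. Add it to $u_1$ and call the result $u_2$. Then $\|u_2(0)-\psi_0\|\leq1/3$ for large $\tau$. The function $F_2=(L+K^{(1)})u_2$ satisfies the assumptions of (\ref{schwarz}) with $G=N=R$, because $\rho_2\geq cR$. Put $\psi=T_1^{-1}u_2$. Then $P_\tau\psi=e^{-iAy\cN}e^{-\cN}F_2$, and (\ref{schwarz}) completes the proof. $\Box$

\section{Failure of analytic hypoellipticity}

{\bf 4.1 The main theorem.} We pass from approximate to exact solutions by the usual argument based on local solvability and Baire's theorem (compare \cite{met1}).

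\begin{theor}
\label{main}
Let $P$ be a sub-Laplacian of an analytic distribution $D$ of rank $l$, and let $\lambda_0$ be a regular covector of $D$. Put $s_0=3$ if $l=2$, and $s_0=2$ if $l\geq3$. Then $\pi(\lambda_0)$ has arbitrarily small neighborhoods $U$ with the following property: for every $s\in[1,s_0)$, the equation $Ph=0$ has a solution $h\in L^2(U)$ which does not belong to $G^s(U)$.
\end{theor}

{\bf Proof.} Note that $R=\tau^{1/s_0}$. Since the Gevrey classes increase with $s$, we may assume that $s>1$. Let $U$ be the cube $|y|,|x|,|v_k|<\delta$, and put $u_\tau=e^\Phi\psi$, with $\psi$ from Proposition \ref{ampl}. We have
$$|e^\Phi|\leq e^{-\tau x^4+CR|y|}.$$
Let us compare $-\widehat P\psi$ with $P_\tau\psi$. In the region $|x|\leq\tau^{-1/10}$ the difference consists of terms (\ref{ordered}) with coefficients $f-f^J$. These coefficients are $O(e^{-R})$ on $U$ if $\delta$ is small. In the region $|x|>\tau^{-1/10}$ we have $e^{-\tau x^4}\leq e^{-\tau^{3/5}}\leq e^{-R}$. All derivatives of $\psi$ that occur are $O(\tau^Ce^{CR\delta})$ in $L^2(U)$, by Proposition \ref{ampl} and (\ref{ladder}). Therefore
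$$\|u_\tau\|_{L^2(U)}\leq\tau^Ce^{CR\delta},\qquad\|Pu_\tau\|_{L^2(U)}\leq\tau^Ce^{CR\delta}\bigl(e^{-cR}+e^{-R}\bigr),$$
with constants independent of $\delta$. We take $\delta$ so small that the last expression is $O(e^{-c_1R})$ for some $c_1>0$.

For $\phi\in C_c^\infty(U)$, integration by parts gives
$$-\re\langle P^*\phi,\phi\rangle\geq\tfrac12\|X_0\phi\|^2-C\|\phi\|^2 .$$
Integrating $X_0(y|\phi|^2)$ gives $\|\phi\|\leq C\delta\|X_0\phi\|$ for small $\delta$. Hence $\|\phi\|\leq C\|P^*\phi\|$ if $\delta$ is small enough, and we fix such a $\delta$. By duality, every equation $Pu=f$ with $f\in L^2(U)$ has a solution of norm at most $C\|f\|$. Thus the Hilbert space $\mathcal K=\{h\in L^2(U):Ph=0\}$ contains functions $h_\tau$ with $\|h_\tau-u_\tau\|_{L^2(U)}=O(e^{-c_1R})$.

Suppose that $\mathcal K\subset G^s(U)$. Take a $G^s$ cutoff $\chi=\chi_1\chi_2$, compactly supported in $U$ and equal to $1$ on the cube of half the size. Here $\chi_1$ depends only on $z$, $\chi_2$ depends only on the other coordinates, and $0\leq\chi_1,\chi_2\leq1$. Let $\Theta_\tau$ be the Fourier projection in $L^2(\mathbb R^n)$ onto the $z$-frequencies of modulus at least $\tau/2$. The Fourier transform of a compactly supported $G^s$ function decays like $\exp(-c|\cdot|^{1/s})$. So $\mathcal K$ is the union of the closed, convex, symmetric sets
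$$\bigl\{h\in\mathcal K:\ \|\Theta_\tau(\chi h)\|\leq j\exp(-\tau^{1/s}/j)\ \mbox{ for all }\tau\geq1\bigr\},\qquad j=1,2,\ldots$$
By Baire's theorem one of them contains a ball around $0$, that is,
$$\|\Theta_\tau(\chi h)\|\leq Ce^{-c\tau^{1/s}}\|h\|_{L^2(U)}\qquad\mbox{for all }h\in\mathcal K .$$
We apply this to $h_\tau$. Since $R=o(\tau^{1/s})$, we get
\begin{equation}
\label{small}
\|\Theta_\tau(\chi u_\tau)\|=O(e^{-c_1R}).
\end{equation}

On the other hand, $\psi(y)\in\cH_R$, so (\ref{ladder}) implies
$$\|z^J\psi(y)\|+\|(\tau^{-1}\partial_z)^J\psi(y)\|\leq(C\tau^{-1/4})^J\|\psi(y)\|.$$
Hence the part of $\psi(y)$ in $|z|\geq\delta/2$ has norm at most $e^{-R}\|\psi(y)\|$, and so does its part with $z$-frequencies of modulus at least $\tau/2$. The function $\Phi-i\tau z$ does not depend on $z$. Therefore $\chi_2u_\tau$ is defined on $\mathbb R^n$, and both $(1-\chi_1)\chi_2u_\tau$ and $(1-\Theta_\tau)(\chi_2u_\tau)$ are $O(e^{-c_1R})$ in $L^2(\mathbb R^n)$. By (\ref{small}),
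\begin{equation}
\label{small2}
\|\chi_2u_\tau\|_{L^2(\mathbb R^n)}=O(e^{-c_1R}).
\end{equation}

Finally, $\psi_0$ concentrates at the origin on the scales $|v|\sim\tau^{-1/2}$ and $|x|\sim\varepsilon\leq\tau^{-1/3}$, see (\ref{psi0}). So at $y=0$ we have $\|\chi_2e^\Phi\psi_0\|\to1$ and $|\chi_2e^\Phi|\leq1$. By Proposition \ref{ampl} it follows that $\|\chi_2u_\tau(y,\cdot)\|\geq1/2$ for $|y|\leq\tau^{-C}$, with a sufficiently large $C$. This contradicts (\ref{small2}). $\Box$

\medskip
{\bf 4.2 Sums of two squares.}

\begin{theor}
\label{two}
Let $X_1,X_2$ be real analytic vector fields on a manifold of dimension $n\geq4$, and assume that together with their iterated brackets they span every tangent space. Then for $1\leq s<3$ the operator $X_1^2+X_2^2$ is not $G^s$ hypoelliptic on any nonempty open set. In particular, it is nowhere analytic hypoelliptic. The same holds after adding lower order terms as in {\rm (\ref{P})}.
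\end{theor}

{\bf Proof.} Every nonempty open set contains a smaller one on which $D={\rm span}(X_1,X_2)$, $D^2$ and $D^3$ have constant ranks. The ranks of $D$ and $D^2$ are at most $2$ and $3$. Since $n\geq4$, neither of these distributions is involutive. So their ranks are exactly $2$ and $3$, and the rank of $D^3$ is at least $4$. Thus $(D^2)^\perp\backslash(D^3)^\perp$ is nonempty there, and Theorem \ref{main} applies. $\Box$

\medskip
Christ's theorem \cite{christ2} concerns independent, analytic, bracket generating fields $X_1,X_2$ in dimension $3$. It states that $X_1^2+X_2^2$ is not analytic hypoelliptic if there is a nonconstant curve, tangent to their span, along which $X_1,X_2,[X_1,X_2]$ are dependent. The projection of a Treves curve is such a curve. Combining this with Theorem \ref{two}, we get

\begin{cor}
Treves' conjecture holds in every dimension for $X_1^2+X_2^2$, where $X_1,X_2$ is any analytic frame of a bracket generating rank $2$ distribution.
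\end{cor}

By the theorem of Derridj and Zuily \cite{dz} (see also \cite{abc}), a sum of squares of analytic vector fields whose brackets of length at most $r$ span the tangent space is $G^s$ hypoelliptic for $s\geq r$. This gives the exact threshold in the following cases.

\begin{cor}
\label{sharp}
Let $P=\sum X_i^2$, where the $X_i$ form an analytic frame of $D$ on $U$. If $D$ has growth vector $(2,3,4)$ with $n=4$, or $(2,3,5)$ with $n=5$, then $P$ is $G^s$ hypoelliptic on $U$ if and only if $s\geq3$. If $D^2=TU$ and $D$ has a regular covector over $U$, then $P$ is $G^s$ hypoelliptic on $U$ if and only if $s\geq2$.
\end{cor}

{\bf 4.3 Generic distributions.} We equip the space of smooth rank $l$ distributions on $M$ with the Whitney $C^\infty$ topology. Analytic distributions are dense in it. We use \cite[Theorem 2.4]{cjt}: {\it there is an open dense set $\mathcal O_1$ of distributions for which every nonconstant abnormal trajectory is of minimal order.} Here an abnormal trajectory is the projection of an abnormal extremal. Minimal order means that it has an abnormal lift along which, at almost every time, the Goh matrix has rank $l-1$ after the row $(\vec h_{X_i}\Pf)_{i=1}^l$ is appended for even $l$. This rank condition is Definition \ref{regdef}.

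\begin{theor}
\label{generic}
Let $2\leq l<n$. There is an open dense set $\mathcal O$ of rank $l$ distributions on $M$ such that, for every analytic $D\in\mathcal O$ and every sub-Laplacian $P$ of $D$, the following statements hold.

1. If $D^\perp$ contains a Treves curve over an open set $U$, then $P$ is not analytic hypoelliptic on $U$, and it is not $G^s$ hypoelliptic on $U$ for any $s<2$.

2. The following are equivalent: $P$ is analytic hypoelliptic on $M$; there are no Treves curves; $D$ is fat.
\end{theor}

{\bf Proof.} For $D\in\mathcal O_1$, a Treves curve over $U$ yields a regular covector over $U$. So the first statement follows from Theorem \ref{main}.

Let $\mathcal O_2$ consist of the distributions that are fat or have a regular covector. If $D$ is fat, then it has no Treves curves, and $P$ is analytic hypoelliptic by \cite{treves}, \cite{tart}, \cite{met2}. If $D$ has a regular covector, then all three properties fail, by subsection 2.1 and Theorem \ref{main}. It remains to show that $\mathcal O_2$ is open and dense, and then to put $\mathcal O=\mathcal O_1\cap\mathcal O_2$.

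Fatness is an open condition, and so is the existence of a regular covector for odd $l$. For even $l$ the Pfaffian changes sign at a regular covector. Hence it has a nearby zero for every $C^2$-close distribution, and this zero is regular by continuity.

To prove density, suppose that $G_\lambda$ is degenerate for some $\lambda\in D^\perp$, and put $q=\pi(\lambda)$. Define $D$ near $q$ by $1$-forms $\theta_1,\ldots,\theta_{n-l}$ with $\theta_1(q)=\lambda$, so that $G_\lambda=-d\theta_1|_{D(q)}$. Add to $\theta_1$ a small compactly supported form which vanishes at $q$. This preserves $D(q)$ and can change $G_\lambda$ by any small skew-symmetric form. We may thus assume that $\dim\ker G_\lambda$ is $1$ for odd $l$ and $2$ for even $l$. For odd $l$ we are done.

For even $l$, take coordinates centered at $q$ such that $\partial_{x_1},\partial_{x_2}$ span $\ker G_\lambda$. Add to $\theta_1$ the form $\epsilon x_1^2dx_2$, multiplied by a cutoff. The $1$-jet of $D$ at $q$ is unchanged, while $d\theta_1$ changes by $2\epsilon x_1dx_1\wedge dx_2$. At a matrix of corank $2$, the differential of the Pfaffian is a nonzero multiple of the restriction to the kernel. Hence the derivative of $\Pf$ along the lift of $\partial_{x_1}$ to $\ker\sigma|_{D^\perp}(\lambda)$ changes by a nonzero multiple of $\epsilon$. So $\lambda$ is regular for all small $\epsilon\neq0$. $\Box$

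\medskip
{\bf 4.4 Examples.}

\medskip
{\bf Example 1. Rolling surfaces.} Consider two analytic Riemannian surfaces rolling on each other with no slip and no twist. Where their Gaussian curvatures at the contact points differ, the admissible velocities form a distribution with growth vector $(2,3,5)$. Already for spheres these distributions are not all equivalent \cite{zel}. By Corollary \ref{sharp}, the Gevrey threshold of $X_1^2+X_2^2$ is exactly $3$ for each of them and for every analytic frame.

\medskip
{\bf Example 2. Real hypersurfaces.} Let $D$ be the complex tangent distribution of a real analytic hypersurface in $\mathbb C^{k+1}$, $k\geq2$. Up to a nonvanishing factor, $\Pf$ is the determinant of the Levi form. Suppose that at a point $q$ the kernel of the Levi form is a complex line, and that the differential of the determinant does not vanish on this line. Then the covectors of $D^\perp$ over $q$ are regular, and $D^2=TM$ near $q$. So the sum of squares of any analytic frame of $D$ is $G^s$ hypoelliptic near $q$ exactly for $s\geq2$, although it is analytic hypoelliptic off the hypersurface where the Levi form degenerates.

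\end{document}
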